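# The Stokes operator on convex domains: $H^2$-regularity, gradient bounds and $H^\infty$-calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every bounded convex domain in $\mathbb R^d$, $d\ge2$, we prove $H^2\times H^1$ regularity and a Lipschitz estimate for the no-slip Stokes system. We also prove the resolvent estimate in $L^p_\sigma$ for $1<p\le\infty$, which answers a question of Maz'ya in all dimensions, and a bounded $H^\infty$-calculus for $1<p<\infty$. The method enlarges the known ranges of exponents on Lipschitz domains as well.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain. Consider
$$-\Delta u+\nabla\phi=f,\qquad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
For $1<p<\infty$, let $L^p_\sigma$ and $W^{1,p}_{0,\sigma}$ be the closures of the solenoidal test fields in $L^p$ and $W^{1,p}$. Put $L^\infty_\sigma=L^\infty\cap L^2_\sigma$. Let $\mathbb P$ be the Helmholtz projection and $A$ the self-adjoint Stokes operator on $L^2_\sigma$. We write $A_p$ for its part in $L^p_\sigma$ if $p\ge2$, and for its closure in $L^p_\sigma$ if $p<2$. The *resolvent estimate in $L^p_\sigma$* is the statement that, for every $\theta>0$,
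$$(1+|\lambda|)\,\|(\lambda+A_p)^{-1}f\|_p\le C_\theta\|f\|_p,\qquad f\in L^p_\sigma,\quad |\arg\lambda|\le\pi-\theta. \tag{1.2}$$

**Theorem A.** *Let $\Omega$ be bounded and convex.*

*(a) For $1<p<\infty$ and $f\in W^{-1,p}$, problem (1.1) has a unique solution in $W^{1,p}_0\times L^p$ with $\int\phi=0$, and $\|\nabla u\|_p+\|\phi\|_p\le C\|f\|_{W^{-1,p}}$.*

*(b) For $1<p\le2$, we have $\|\nabla^2u\|_p+\|\nabla\phi\|_p\le C\|f\|_p$. For $p=2$ the constant depends only on $d$ and the ratio of diameter to inradius.*

*(c) For $q>d$, we have $\|\nabla u\|_\infty\le C\|f\|_q$.*

**Theorem B.** *Let $\Omega$ be bounded and convex. Then (1.2) holds for $1<p\le\infty$. For $1<p<\infty$, the operator $A_p$ has a bounded $H^\infty$-calculus of angle $0$, hence maximal regularity, and $D(A_p^{1/2})=W^{1,p}_{0,\sigma}$. For $1<p\le2$, $D(A_p)=W^{2,p}\cap W^{1,p}_{0,\sigma}$.*

Say that $\Omega$ satisfies $(W_m)$ if the $H^1_0$ solution of (1.1) obeys $\|\nabla u\|_m\le C\|f\|_{W^{-1,m}}$.

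**Theorem C.** *Let $\Omega$ be a bounded Lipschitz domain satisfying $(W_m)$ for some $2<m<\infty$. Let $2<p\le\infty$ and $\frac1p>\frac1m-\frac1d$. Then (1.2) holds. If $p<\infty$, then $A_p$ has a bounded $H^\infty$-calculus of angle $0$.*

Every bounded Lipschitz domain satisfies $(W_m)$ for some $m>\frac{2d}{d-1}$ [BS, MW]. So Theorem C covers all $p>2$ if $d\le3$, and $2<p<\frac{2d}{d-3}+\varepsilon$ if $d\ge4$. We do not claim that the latter range is sharp.

### Previous results and what is new

*Stationary problem.* $H^2$-regularity is due to Kellogg and Osborn [KO] for convex polygons and to Dauge [Da] for convex polyhedra in $\mathbb R^3$. Tolksdorf [T2] records it as open for general convex domains. Gradient bounds were known for planar convex domains (Kozlov and Maz'ya [KM1]) and for convex polyhedra in $\mathbb R^3$ (see [MR]).

*Resolvent.* Maz'ya [Ma, Problem 66] asked whether the resolvent estimate holds on convex domains for all $1<p<\infty$; see the account in [T2]. On Lipschitz domains it holds for
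$$\Big|\frac1p-\frac12\Big|<\frac1{2d}+\varepsilon, \tag{1.3}$$
by Shen [S2] for $d\ge3$ and by Gabel and Tolksdorf [GT] for $d=2$. Geng and Shen [GS2] reached $p=\infty$ for $d=2$. Shen [S3] recently did so for $d=3$, which settled Maz'ya's question for $d\le3$. He notes that (1.3) remains the best known range on Lipschitz domains for $d\ge4$.

*Functional calculus.* On Lipschitz domains, the $H^\infty$-calculus, maximal regularity and the square root domain were known in the range (1.3) [KW, T1, GT]. For all $1<p<\infty$, Breit and Gaudin [BG] obtained the calculus on $C^{1,\alpha}$ domains, and Liang [Li] obtained maximal regularity on $C^1$ domains.

To my knowledge, the following are new:

- Theorem A(b) for general convex domains, and A(a), (c) in the stated generality for $d\ge3$.
- The resolvent estimates of Theorems B and C outside (1.3) for $d\ge4$.
- The $H^\infty$-calculus, maximal regularity and square root statements outside (1.3), including for $d=3$.

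### Method

Simonett and Wilke [SW] obtain the $H^\infty$-calculus on a closed surface from the observation that, for solenoidal data, the pressure is of lower order. The resolvent can then be compared with Euclidean resolvents, with a remainder that is integrable in $\lambda$. Their pressure estimate fails at a no-slip wall [T2]. In Section 6 we show that the pressure is generated in a boundary layer of width $|\lambda|^{-1/2}$ and is of lower order away from it. This makes the remainder integrable after pairing with a test function.

That argument needs stationary regularity. We obtain it in Sections 3–5, starting from another tool of [SW]: Korn's inequality for the surface deformation tensor, which we apply on the unit sphere.

Several other ideas are borrowed. The analysis of the operator pencil follows Kozlov, Maz'ya and Schwab [KMS], who treated three-dimensional cones. The exponential factor in Theorem 4.1 is in the spirit of [KM1, KM2]. Counting non-conical scales is as in [CN]. Localizing at a large multiple of $|\lambda|^{-1/2}$ is the Masuda–Stewart technique, used for the Stokes system in [AGH, GS2, S3].

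## 2. Preliminaries

Functions on a domain are extended by zero, and $\delta$ is the distance to its boundary. Products of vectors and matrices are bilinear. We write $\|\cdot\|_U$ for the $L^2(U)$ norm. The space $W^{-1,p}$ is normed by duality with $\|\nabla v\|_{p'}$. We use the following known results.

**(P1)** [Ga, Ch. III] On a bounded Lipschitz domain, for $1<p<\infty$, the divergence has a bounded linear right inverse from mean-zero $L^p$ to $W^{1,p}_0$. Hence $\|\phi\|_p\le C\|\nabla\phi\|_{W^{-1,p}}$ if $\int\phi=0$. If the domain is star-shaped with respect to a ball, the constants depend only on $d$, $p$ and the ratio of the two diameters.

**(P2)** [Ga, Ch. IV] Solutions of the Stokes system in $B_1$ satisfy
$$\|\nabla^2u\|_{B_{1/2}}\le C(\|\nabla u\|_{B_1}+\|f\|_{B_1}),\qquad \sup_{B_{1/2}}|\nabla u|\le C(\|\nabla u\|_{B_1}+\|f\|_{L^q(B_1)})\quad(q>d).$$
If $f=0$, then also $\sup_{B_{1/2}}|u|\le C\|u\|_{B_1}$. A solution with $f=0$ in a half-ball, vanishing on the flat part, is smooth up to that part and satisfies $\sup_{B_{1/2}^+}|\nabla^2u|\le C\|\nabla u\|_{B_1^+}$.

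**(P3)** [S1, Theorem 3.3] Let $T$ be a bounded linear operator between $L^2$ spaces of tensor fields on a bounded Lipschitz domain $\Omega$. Suppose that
$$\sup_{B(x,r)}|Tg|\le Cr^{-d/2}\|Tg\|_{B(x,8r)}$$
whenever $x\in\overline\Omega$, $r$ is small and $g=0$ on $B(x,16r)$. Then $T$ is bounded on $L^p$ for $2<p<\infty$.

**The local setting.** Let $n=(0,\dots,0,1)$. Let $\mathcal C_\kappa$ be the class of open convex sets $G\subset\{x_d>0\}$ such that $0\in\partial G$ and $G\cap B_1$ contains a ball of radius $\kappa$. For $r\le1$ we have $G\subset r^{-1}G$, so $r^{-1}G\in\mathcal C_\kappa$. Put $G_r=G\cap B_r$ and
$$\beta(r)=r^{-1}\max\{y_d:\ y\in\overline{B_r}\setminus G\}\in[0,1].$$
This function is nondecreasing, because $y\notin G$ implies $sy\notin G$ for $s\ge1$.

A *solution in $G_R$* is a pair $(u,\phi)\in H^1(B_R)\times L^2(G_R)$ that solves the Stokes system in $G_R$, with $u=0$ a.e. outside $G$. It is *homogeneous* if $f=0$. Put
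$$E(r)=r^{-d/2}\|\nabla u\|_{G_r},$$
and let $\phi_r$ be the mean of $\phi$ on $G_r$. In Sections 3 and 4, constants depend only on $d$, $\kappa$ and the indicated parameters.

For homogeneous solutions and $r\le R\le1$,
$$r^{-1}\|u\|_{G_r}+\|\phi-\phi_r\|_{G_r}\le C\|\nabla u\|_{G_r},\qquad \|\nabla u\|_{G_{r/2}}\le Cr^{-1}\|u\|_{G_r}. \tag{2.1}$$
The first bound is Poincaré's inequality and (P1). For the second, testing with a cutoff of $u$ gives $\|\nabla u\|^2_{G_s}\le C(s'-s)^{-1}\|\nabla u\|_{G_{s'}}\|u\|_{G_r}$ for $r/2\le s<s'\le r$. The usual absorption lemma then applies.

## 3. Convex cones

**Proposition 3.1.** *Let $K\in\mathcal C_\kappa$ be a cone with $\beta(1)\ge b>0$. There are $\varepsilon,C>0$, depending only on $d,\kappa,b$, such that every homogeneous solution in $K_1$ satisfies $E(r)\le Cr^\varepsilon E(1)$ for $r\le1$.*

*Proof.* Let $S$ be the unit sphere and $\omega=K\cap S$. In this proof, functions and fields on $S$ are complex, lie in $H^1(S)$ and vanish outside $\omega$, unless stated otherwise.

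**Step 1: two coercive forms.** For a tangential field $w$, let $\nabla w$ be its covariant derivative and $\mathcal Dw$ the symmetric part of $\nabla w$. The Ricci curvature of $S$ is $d-2$, so integration by parts gives
$$2\int_S\mathcal Dw:\mathcal Dw'=\int_S\nabla w:\nabla w'+\operatorname{div}w\,\operatorname{div}w'-(d-2)\,w\cdot w'. \tag{3.1}$$
The Killing fields of $S$ are restrictions of skew linear maps, so no nonzero one vanishes on a hemisphere. As in the proof of Korn's inequality in [SW], (3.1) and Rellich's theorem yield
$$\|\mathcal Dw\|_S^2\ge c\|w\|_{H^1}^2. \tag{3.2}$$

We claim that scalar functions $a$ of mean zero satisfy
$$\int_S|\nabla a|^2-2d|a|^2\ge c\|a\|_{H^1}^2. \tag{3.3}$$
Choose $y\in\overline{B_1}\setminus K$ with $y_d\ge b$, and a unit vector $\nu$ with $y\cdot\nu\le0<x\cdot\nu$ for all $x\in K$. The ball $B(y-b\nu/2,b/2)$ misses both $K$ and $-K$. Hence $\tilde a(\theta)=a(\theta)+a(-\theta)$ vanishes on a spherical cap $\Gamma$ of radius $cb$.

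Since $\tilde a$ is even and has mean zero, $\tilde a=Y+a_1$ on $S$, where $Y$ is a spherical harmonic of degree 2 and $a_1$ contains only degrees at least 4. Degree 2 has eigenvalue $2d$, and $\omega\cap(-\omega)=\emptyset$. So the left side of (3.3) is at least $c\|a_1\|_{H^1}^2$. By finite dimensionality, $\|Y\|_{H^1}\le C\|Y\|_\Gamma=C\|a_1\|_\Gamma$. This proves (3.3).

We also need a right inverse of the divergence on $\omega$. For $a\in L^2(\omega)$ of mean zero, use (P1) to solve $\operatorname{div}W=a(x/|x|)$ with $W\in H^1_0(K_1)$. Let $\mathcal Ba$ be the tangential part of $d\int_0^1r^{d-2}W(r\theta)\,dr$. The polar formula for the divergence gives $\operatorname{div}\mathcal Ba=a$, and Cauchy–Schwarz gives $\|\mathcal Ba\|_{H^1}\le C\|a\|_S$.

**Step 2: the pencil.** For $s\in\mathbb C$, put
$$s^*=2-d-s,\qquad z=(1-s)(s+d-1)=ss^*+d-1,\qquad \langle s\rangle=1+|\operatorname{Im}s|.$$
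Let $H_s$ be the space of fields $U=a\theta+w$, with $w$ tangential, such that
$$(s+d-1)a+\operatorname{div}w=0.$$
This condition says that $|x|^sU(x/|x|)$ is solenoidal. For $U\in H_s$ and $V=a'\theta+w'\in H_{s^*}$, define
$$q_s(U,V)=\int_S\nabla_SU:\nabla_SV+ss^*\,U\cdot V,\qquad |U|_s^2=\|\nabla_SU\|_S^2+\langle s\rangle^2\|U\|_S^2,$$
where $\nabla_S$ acts on Cartesian components.

For a tangent vector $\tau$ we have $\partial_\tau U=(\partial_\tau a-w\cdot\tau)\theta+a\tau+\nabla_\tau w$. Therefore
$$\int_S\nabla_SU:\nabla_SV=\int_S\nabla a\cdot\nabla a'+(d-1)aa'+2a\operatorname{div}w'+2a'\operatorname{div}w+w\cdot w'+\nabla w:\nabla w'.$$
The constraints give $a\operatorname{div}w'+a'\operatorname{div}w=-d\,aa'$ and $\operatorname{div}w\operatorname{div}w'=z\,aa'$. With (3.1) we obtain
$$q_s(U,V)=\int_S(\nabla a\cdot\nabla a'-2d\,aa')+\int_S(2\mathcal Dw:\mathcal Dw'+z\,w\cdot w'). \tag{3.4}$$

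Let $X$ be the space of pairs $(a,w_0)$ with $\int a=0$ and $w_0$ tangential and solenoidal, with the $H^1$ norm. The map
$$J_s(a,w_0)=a\theta+w_0-(s+d-1)\mathcal Ba$$
takes $X$ into $H_s$, and is an isomorphism if $s\ne1-d$. The bilinear form $q_s(J_s\cdot,J_{s^*}\cdot)$ defines an operator $\mathcal L(s):X\to X^*$ that is polynomial in $s$.

**Step 3: invertibility.** We show that, for some $\varepsilon>0$, $\mathcal L(s)$ is invertible on the strip $\Pi=\{\frac{1-d}2\le\operatorname{Re}s\le1+\varepsilon\}$, and that
$$|U|_s\le C\sup_{0\ne V\in J_{s^*}X}\frac{|q_s(U,V)|}{|V|_s},\qquad U\in H_s,\ s\in\Pi. \tag{3.5}$$

At $s=1$ the form on $X\times X$ is
$$\int_S(\nabla a\cdot\nabla a'-2d\,aa')+2\int_S\mathcal D(w_0-d\,\mathcal Ba):\mathcal Dw_0'.$$
It is triangular, and its diagonal entries are coercive by (3.2) and (3.3). So $\|\mathcal L(1)^{-1}\|\le C$. A Neumann series proves the assertion on a disc $|s-1|\le\varepsilon_1$.

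Next,
$$\operatorname{Re}z=(1-\operatorname{Re}s)(\operatorname{Re}s+d-1)+(\operatorname{Im}s)^2.$$
Take $\varepsilon$ small compared with $\varepsilon_1^2$. On the part of $\Pi$ outside the disc, we then have $\operatorname{Re}z\simeq|z|\simeq\langle s\rangle^2$ and $|s+d-1|\simeq\langle s\rangle$. Hence $k=|s+d-1|^2/z$ satisfies $\operatorname{Re}k\simeq|k|\simeq1$.

The map $U=a\theta+w\mapsto V=k\bar a\theta+\bar w$ is an antilinear bijection from $H_s$ to $H_{s^*}$, with $|V|_s\simeq|U|_s$. By (3.2)–(3.4),
$$\operatorname{Re}q_s(U,V)\ge c\big(\|a\|_{H^1}^2+\|w\|_{H^1}^2+\langle s\rangle^2\|w\|_S^2\big)\ge c|U|_s^2.$$
The last inequality uses $\langle s\rangle\|a\|_S\le C\|\operatorname{div}w\|_S$. The Lax–Milgram lemma completes this step.

**Step 4: Mellin transform.** Normalize $E(1)=1$ and $\phi_1=0$. Let $\chi(r)$ be a smooth cutoff, equal to 1 for $r\le1/2$ and to 0 for $r\ge3/4$. The flux of $u$ through each sphere vanishes, so we may define
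$$\tilde u(r\theta)=\chi(r)u(r\theta)-r\chi'(r)\,\mathcal B\big(\theta\cdot u(r\theta)\big).$$
This field is solenoidal, vanishes outside $K_1$, equals $u$ on $B_{1/2}$, and satisfies $\|\tilde u\|_{H^1}\le C$.

Put $\chi_1(x)=\chi(2|x|)$. If $v\in H^1(B_1)$ is solenoidal and vanishes outside $K$, then testing the equation with $\chi_1v$ gives
$$\int\nabla\tilde u:\nabla v=\ell(v):=\int\nabla\tilde u:\nabla((1-\chi_1)v)+\int\phi\,v\cdot\nabla\chi_1.$$
Moreover, $|\ell(v)|\le C\|v\|_{H^1(B_1\setminus B_{1/4})}$.

For $\operatorname{Re}s<1-d/2$, the transform $U(s)=\int_0^1r^{-s-1}\tilde u(r\,\cdot)\,dr$ is holomorphic in $s$ and lies in $H_s$. For such $s$ and $V\in H_{s^*}$, the field $v=|x|^{s^*}V$ is admissible above. In polar coordinates the identity becomes
$$q_s(U(s),V)=\ell(|x|^{s^*}V).$$
The functional $\ell_s=\ell(|x|^{s^*}J_{s^*}\cdot)\in X^*$ is entire in $s$, and $|\ell(|x|^{s^*}V)|\le C|V|_s$ on $\Pi$. Thus $J_s\mathcal L(s)^{-1}\ell_s$ continues $U$ holomorphically to $\Pi$. By (3.5), $\|U(s)\|_S\le C/\langle s\rangle$ there.

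Shifting the line of inversion to $\operatorname{Re}s=1+\varepsilon$ and applying Plancherel's theorem gives
$$\int_0^1r^{-2-2\varepsilon}\|\tilde u(r\,\cdot)\|_S^2\,\frac{dr}r\le C.$$
So $\|u\|_{K_r}\le Cr^{d/2+1+\varepsilon}$, and (2.1) finishes the proof. ∎

## 4. Decay at a convex boundary point

In Sections 4 and 5 we may assume that solutions are real.

**Theorem 4.1.** *Let $G\in\mathcal C_\kappa$ and $0<r\le R\le1$. Every homogeneous solution in $G_R$ satisfies*
$$E(r)\le C\exp\Big(-c\int_r^R\beta(s)\,\frac{ds}s\Big)E(R).$$

Boundedness of $E$ will give the Lipschitz estimate, and the exponential factor will give $H^2$-regularity. By scaling we take $R=1$. In the three lemmas below, $u$ is a homogeneous solution in $G_1$.

### Scales at which the boundary is not flat

**Lemma 4.2.** *For each $b>0$ there are $\varepsilon,C>0$ such that $\beta(r)\ge b$ implies $E(r)\le Cr^\varepsilon E(1)$.*

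*Proof.* By Proposition 3.1, there are $\rho\le1/2$ and $\varepsilon>0$ such that $E(\rho)\le\frac12\rho^\varepsilon E(1)$ on all cones in $\mathcal C_\kappa$ with $\beta\ge b$. The function $\Theta(s)=|B_1\cap s^{-1}G|$ is nonincreasing. We claim that, for some $\eta>0$,
$$\beta(\tfrac12)\ge b\ \text{ and }\ \Theta(\tfrac12)-\Theta(1)\le\eta\quad\Longrightarrow\quad E(\rho)\le\rho^\varepsilon E(1). \tag{4.1}$$

Otherwise there are counterexamples $(G^j,u^j,\phi^j)$ with $\eta=1/j$, $E(1)=1$ and mean-zero pressures. Along a subsequence, the sets $G^j_1$ converge in the Hausdorff sense to an open convex set $U$ that contains a ball of radius $\kappa$. Compact subsets of $U$ eventually lie in $G^j$.

The open convex sets $U\subset B_1\cap2U$ have equal measure, so they coincide. By induction, $U=B_1\cap2^kU$ for all $k$. Hence $U=K_1$ for a cone $K\in\mathcal C_\kappa$, and this cone has $\beta\ge b$.

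By (2.1) we may assume that $u^j\rightharpoonup u$ in $H^1(B_1)$ and $\phi^j\rightharpoonup\phi$ in $L^2(B_1)$. The limit is a homogeneous solution in $K_1$ with $E(1)\le1$. For $\zeta\in C_c^\infty(B_1)$,
$$\int\zeta|\nabla u^j|^2=\int\big(\phi^ju^j-(\nabla u^j)^Tu^j\big)\cdot\nabla\zeta .$$
The same identity holds for the limit, and $u^j\to u$ in $L^2$. So $\nabla u^j\to\nabla u$ in $L^2(B_{1/2})$. The limit therefore has $E(\rho)\ge\rho^\varepsilon$, a contradiction. This proves (4.1).

Apply (4.1) to $\rho^{-k}G$ for those $k$ with $\rho^{k+1}\ge r$. Since $\sum_k(\Theta(\rho^k/2)-\Theta(\rho^k))\le|B_1|$, its hypothesis fails for at most $|B_1|/\eta$ of these $k$. For them, use the trivial bound $E(\rho^{k+1})\le\rho^{-d/2}E(\rho^k)$. ∎

### Scales at which the boundary is almost flat

Define the distance from shear flows by
$$e(r)=\min_{a\perp n}\,r^{-d/2}\|\nabla u-a\otimes n\|_{G_r},$$
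and let $a(r)$ be the minimizer. Then $E(r)\simeq|a(r)|+e(r)$. Since $u-ax_d$ satisfies the same differential equations as $u$, (P1) gives
$$\|\phi-\phi_r\|_{G_r}\le Cr^{d/2}e(r). \tag{4.2}$$

Suppose $\beta(1)\le1/100$. Then $G$ contains $B_1\cap\{x_d>\beta(1)\}$. So within $B_{9/10}$, $G$ is the epigraph of a convex function $\psi(x')$ with $0\le\psi\le\beta(1)$. By convexity, $|\nabla\psi|\le C\beta(1)$ for $|x'|\le3/4$.

**Lemma 4.3.** *For $0<\rho\le1/16$,*
$$e(\rho)\le C_1\rho\,e(1)+C_\rho\,\beta(1)E(1),$$
*where $C_1$ is independent of $\rho$.*

*Proof.* Write $\beta=\beta(1)$. If $\beta>1/100$, the claim follows from $e(\rho)\le\rho^{-d/2}E(1)$. Otherwise let $\Psi(y)=(y',y_d+\psi(y'))$. This map preserves volume, $D\Psi=I+O(\beta)$, and $G_\rho\subset\Psi(B_\rho^+)$.

By (2.1), $u\circ\Psi$ solves a Stokes system in $B_{1/2}^+$ whose force in $W^{-1,2}$ and whose divergence in $L^2$ have norm at most $C\beta E(1)$. Remove the divergence by (P1), after extending it to a mean-zero function on $B_1^+$. Remove the resulting force by solving a Dirichlet problem in $B^+_{1/2}$. This produces a homogeneous solution $h$ in $B_{1/2}^+$, vanishing on the flat part, with
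$$\|(\nabla u)\circ\Psi-\nabla h\|_{B_{1/2}^+}\le C\beta E(1).$$
Applying (P2) to $h-a(1)y_d$ gives $|\nabla^2h|\le C(e(1)+\beta E(1))$ on $B_{1/4}^+$. The boundary condition and $\operatorname{div}h=0$ force $\nabla h(0)=a'\otimes n$ with $a'\perp n$. Use $a'$ in the definition of $e(\rho)$. ∎

Fix $\rho\le1/16$ with $C_1\rho\le1/4$ for the rest of the proof of Theorem 4.1. The next lemma shows that convexity reduces the shear as the scale decreases.

**Lemma 4.4.** *There are vectors $\alpha(r)\perp n$ such that, whenever $\beta(r)\le1/100$,*
$$|\alpha(r)-a(r)|\le C\big(e(r)+\beta(r)|a(r)|\big), \tag{4.3}$$
$$|\alpha(\rho r)-\alpha(r)+M_ra(r)|\le C\beta(r)e(r). \tag{4.4}$$
*Here $M_r$ is a symmetric matrix on $n^\perp$ with $c\beta(\rho r)\le M_r\le C\beta(r)$.*

*Proof.* For $\xi\perp n$, put
$$P=x_d(\xi\cdot x)|x|^{-d-2},\qquad Z=Px.$$
The function $P$ is harmonic and homogeneous of degree $-d$. So $\operatorname{div}Z=0$ and $\Delta Z=2\nabla P$ away from $0$.

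Let $\eta$ be smooth, radial and nonincreasing, equal to 1 on $B_{1/4}$ and supported in $B_{1/2}$. Put $\eta_r=\eta(\cdot/r)$ and
$$I_r(u,\phi)=\int_G\big(u\cdot\partial_jZ-Z\cdot\partial_ju+\phi Z_j-2Pu_j\big)\,\partial_j\eta_r,$$
with summation over $j$. For the half-space and the flow $u=ax_d$, $\phi=0$, the radial component of the bracket is $-(d+2)P\,u\cdot x/|x|$. In that case
$$I_r=k_d\,a\cdot\xi,\qquad k_d=(d+2)\int_{S\cap\{\theta_d>0\}}\theta_1^2\theta_d^2>0.$$
In general, define $\alpha(r)$ by $k_d\,\alpha(r)\cdot\xi=I_r(u,\phi-\phi_r)$ for all $\xi\perp n$.

This definition respects scaling. So take $r=1$, $|\xi|=1$ and $\phi_1=0$, and write $a,e,\beta$ for the values at scale 1. Integration along vertical segments gives $\|u-ax_d\|_{G_{1/2}}\le C(e+\beta|a|)$. Together with (4.2) and $|B_{1/2}^+\setminus G|\le C\beta$, this proves (4.3).

For (4.4), put $\zeta=\eta_1-\eta_\rho\ge0$ and
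$$\Lambda(Y)=\int_G\nabla u:\nabla Y-\phi\operatorname{div}Y.$$
Testing the equation for $Z$ with $\zeta u$ gives
$$I_\rho(u,\phi)-I_1(u,\phi)=\Lambda(\zeta Z).$$
The field $Y=\zeta\,\psi(x')(\xi\cdot x)|x|^{-d-2}x$ agrees with $\zeta Z$ on $\partial G_1$. By the equation for $u$, $\Lambda(\zeta Z)=\Lambda(Y)$. Since $|\nabla Y|\le C\beta$, (4.2) gives
$$\Lambda(Y)=\int_Ga\cdot\partial_dY+O(\beta e)=-k_d\,Ma\cdot\xi+O(\beta e),$$
where, with $\hat x=(x',\psi(x'))$,
$$M=\frac1{k_d}\int\zeta(\hat x)\,\psi(x')\,\frac{x'\otimes x'}{|\hat x|^{d+2}}\,dx'.$$

Replacing $\phi$ by $\phi-\phi_\rho$ changes $I_\rho$ by $-\phi_\rho\int_GZ\cdot\nabla\eta_\rho$. Here $|\phi_\rho|\le Ce$. The integral is $O(\beta)$, because over the half-space it vanishes by oddness in $x'$. This proves (4.4), and clearly $M\le C\beta$.

For the lower bound, choose $|y'|\le\rho$ with $\psi(y')\ge\rho\beta(\rho)$. By convexity, $\psi\ge\psi(y')$ on one side of a hyperplane through $y'$. That side contains a ball of fixed radius inside $\{1/8\le|x'|\le1/5\}$, where $\zeta(\hat x)=1$. The integral of $(\xi\cdot x')^2$ over such a ball is at least $c$. Hence $M\ge c\beta(\rho)$. ∎

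*Proof of Theorem 4.1.* First suppose $\beta(1)\le b$, where $b$ is a small constant. A subscript $k$ denotes the value at scale $\rho^k$. By (4.3), $E_k\simeq|\alpha_k|+e_k$. Lemmas 4.3 and 4.4 give
$$e_{k+1}\le\tfrac12e_k+C_2\beta_k|\alpha_k|,\qquad |\alpha_{k+1}|\le(1-c_2\beta_{k+1}+C_2\beta_k^2)|\alpha_k|+C_2\beta_ke_k.$$
Put $y_k=|\alpha_k|+4C_2\beta_ke_k$. If $c_2b\le1/4$, then $\beta_{k+1}\le\beta_k\le b$ yields
$$y_{k+1}\le(1-c_2\beta_{k+1}+C_3\beta_k^2)\,y_k.$$
If also $C_3b\le c_2/2$, it follows that
$$|\alpha_k|\le Cw_kE(1),\qquad w_k=\exp\Big(-\frac{c_2}2\sum_{j<k}\beta_j\Big).$$
Since $w_{k+1}\ge\frac34w_k$, the recursion for $e_k$ gives $e_k\le Cw_kE(1)$. As $\beta$ is monotone, this proves the theorem when $\beta(1)\le b$.

In general, let $r_*=\inf(\{s\le1:\beta(s)\ge b\}\cup\{1\})$. Above $r_*$, use Lemma 4.2 and $\beta\le1$. Below $r_*/2$, use the case just proved, rescaled. Passing from $r_*$ to $r_*/2$ costs only a constant. ∎

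We now allow a force, and put $F(r)=r^{-d/2}\|\delta f\|_{G_r}$.

**Corollary 4.5.** *Let $u$ be a solution in $G_1$ with $f\in L^2$, and let $0<\rho\le1/16$ be arbitrary. With subscripts denoting values at the scales $r_k=\rho^k$,*
$$e_{k+1}\le C_1\rho\,e_k+C_\rho(\beta_kE_k+F_k), \tag{4.5}$$
$$E_k\le C_\rho\Big(w_{0k}E_0+\sum_{j=0}^kw_{jk}F_j\Big),\qquad w_{jk}=\exp\Big(-c\sum_{j<i\le k}\beta_i\Big). \tag{4.6}$$

*Proof.* Let $v_j\in H^1_0(G_{r_j})$ solve the Stokes system with force $f$. Hardy's inequality for convex sets, $\|v/\delta\|_2\le2\|\nabla v\|_2$, gives $\|\nabla v_j\|_2\le2r_j^{d/2}F_j$. Lemma 4.3, applied to $u-v_k$, gives (4.5). For (4.6), write
$$u=(u-v_0)+\sum_{j<k}(v_j-v_{j+1})+v_k\quad\text{on }G_{r_k}.$$
Apply Theorem 4.1 to $u-v_0$ in $G_1$ and to each $v_j-v_{j+1}$ in $G_{r_{j+1}}$. ∎

## 5. Proof of Theorem A

Normalize $\operatorname{diam}\Omega=1$ and let $\kappa$ be the inradius. Given $x\in\partial\Omega$ and a supporting hyperplane at $x$, a rigid motion puts $\Omega$ in $\mathcal C_\kappa$ with $x$ at the origin. This defines $\beta(x,r)$, $E(x,r)$, $e(x,r)$ and $F(x,r)$.

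### Parts (c) and (a)

If $q>d$, then $F(x,r)\le Cr^{1-d/q}\|f\|_q$. By (4.6) and the energy estimate, $E(x,r)\le C\|f\|_q$ for all $x\in\partial\Omega$ and $r\le1$. Applying (P2) on $B(y,\delta(y))$ for each $y\in\Omega$ proves (c).

Now let $x\in\overline\Omega$, let $r$ be small, and suppose that $f=0$ in $\Omega\cap B(x,8r)$. We claim that
$$\sup_{B(x,r)}|\nabla u|\le Cr^{-d/2}\|\nabla u\|_{B(x,8r)},\qquad \sup_{B(x,r)}|u|\le Cr^{-d/2}\|u\|_{B(x,8r)}. \tag{5.1}$$
At points $y\in \Omega\cap B(x,r)$ with $\delta(y)\ge r$, use (P2). Otherwise let $\hat y$ be a nearest boundary point. By (P2), Theorem 4.1 and (2.1),
$$|\nabla u(y)|+\frac{|u(y)|}{\delta(y)}\le CE(\hat y,2\delta(y))\le CE(\hat y,2r)\le Cr^{-1-d/2}\|u\|_{B(\hat y,4r)}.$$
This proves (5.1).

By (5.1) and (P3), the operator $g\mapsto\nabla u$, where $f=\operatorname{div}g$, is bounded on $L^p$ for $2\le p<\infty$. It equals its transpose, so it is bounded for $1<p<\infty$. In (a), existence follows by density, uniqueness by duality, and the pressure bound from (P1).

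### Part (b) for $p=2$

It suffices to treat smooth convex domains, with a constant depending only on $d$ and $\kappa$. Indeed, a general $\Omega$ can be exhausted by such domains, and the corresponding solutions converge weakly in $H^1_0(\Omega)$ to $u$.

**Step 1: curvature.** Let $\mu=H\,dS$ be the mean curvature measure of $\partial\Omega$. There are $L\ge1$ and $\bar r>0$, depending only on $d$ and $\kappa$, such that for $x\in\partial\Omega$ and $r\le\bar r$,
$$r^{2-d}\mu(B(x,r))\le C\beta(x,Lr),\qquad \beta(x,r)\le Cr^{2-d}\mu(B(x,Lr)). \tag{5.2}$$

To see this, take $x$ as the origin and point the last axis at the centre of an inscribed ball. In $B(x,\kappa/2)$ the boundary is the graph of a convex function $\psi$ with $|\nabla\psi|\le4/\kappa$. Put $\psi_0(y')=\psi(y')-\nabla\psi(0)\cdot y'\ge0$. Then $d\mu\simeq\Delta\psi_0\,dy'$, and $\psi_0$ is comparable to the distance of the graph from its tangent plane at $x$. So (5.2) follows from the two inequalities
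$$\int_{|y'|<r}\Delta\psi_0\le Cr^{d-3}\max_{|y'|\le2r}\psi_0,$$
$$\int_{|y'|<2r}\Delta\psi_0\ge\frac1{2r}\int_{|y'|=2r}\psi_0\ge cr^{d-3}\max_{|y'|\le r}\psi_0.$$
The first is obtained by integrating against a cutoff. The second uses the divergence theorem, the bound $y'\cdot\nabla\psi_0\ge\psi_0$, and subharmonicity. A covering argument also gives $\mu(\partial\Omega)\le C$.

Fix $\rho\le1/16$ such that $4C_1^2\rho\le1$, $2L\rho\le1$ and $2\rho\le\bar r$. Use the notation of Corollary 4.5 at each boundary point, and put
$$\mu_k(x)=r_k^{2-d}\mu(B(x,2r_k)),\qquad \Phi_k=r_k^{-2}\int_{\{\delta<r_k\}}\delta^2|f|^2.$$
Then $\sum_k\Phi_k\le C\|f\|_2^2$. By (5.2), $\mu_k\le C\beta_{k-1}\le C$ for $k\ge1$.

**Step 2: reduction to an integral against $\mu$.** Suppose $r_{k+1}/4<\delta(y)\le r_k/4$. For every $x\in\partial\Omega\cap B(y,r_k/2)$, the ball $B(y,\delta(y)/2)$ lies in $B(x,r_k)$. Apply (P2) to $u$ minus the optimal shear flow at $x$, and average over these $x$. This gives
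$$\|\nabla^2u\|^2_{B(y,\delta(y)/4)}\le Cr_k^{-1}\int_{\partial\Omega\cap B(y,r_k/2)}e_k^2\,dS+C\|f\|^2_{B(y,\delta(y)/2)}.$$
Sum over a Whitney covering, using the energy estimate where $\delta>1/4$:
$$\|\nabla^2u\|_2^2\le C\|f\|_2^2+C\sum_{k\ge0}r_k^{-1}\int e_k^2\,dS.$$

By (4.5) and the choice of $\rho$,
$$r_{k+1}^{-1}e_{k+1}^2\le\tfrac12r_k^{-1}e_k^2+Cr_k^{-1}(\beta_k^2E_k^2+F_k^2).$$
Fubini's theorem gives $r_k^{-1}\int F_k^2\,dS\le C\Phi_k$. For $k\ge2$, (5.2) and Fubini's theorem give
$$r_k^{-1}\int\beta_k^2E_k^2\,dS\le Cr_k^{3-2d}\iint_{|x-y|<Lr_k}\mu(B(x,Lr_k))\,E_k(x)^2\,dS(x)\,d\mu(y)\le C\int\mu_{k-1}E_{k-1}^2\,d\mu.$$
The terms with $k\le1$ are controlled by the energy estimate. Hence
$$\|\nabla^2u\|_2^2\le C\|f\|_2^2+C\int\sum_{k\ge1}\mu_kE_k^2\,d\mu. \tag{5.3}$$

**Step 3: summing over scales.** Fix $x\in\operatorname{supp}\mu$, so that every $\mu_k(x)$ is positive. We have $\sum_{j<i\le k}\beta_i\ge c\sum_{j<i\le k}\mu_i-1$. So for a small $c_0>0$, chosen with $c_0\mu_k\le1/2$, (4.6) gives $E_k\le Cy_k$, where
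$$y_0=\|f\|_2,\qquad y_k=(1-c_0\mu_k)y_{k-1}+F_k.$$
By convexity of the square,
$$y_k^2\le(1-c_0\mu_k)y_{k-1}^2+\frac{F_k^2}{c_0\mu_k}.$$
Summing in $k$ and using $E_k\le CE_{k-1}\le Cy_{k-1}$, we obtain
$$\sum_{k\ge1}\mu_kE_k^2\le C\|f\|_2^2+C\sum_{k\ge1}\frac{F_k^2}{\mu_k}.$$
Finally, $B(y,r_k)\subset B(x,2r_k)$ whenever $|x-y|<r_k$. Therefore
$$\int\frac{F_k^2}{\mu_k}\,d\mu=r_k^{-2}\int\delta(y)^2|f(y)|^2\int_{B(y,r_k)}\frac{d\mu(x)}{\mu(B(x,2r_k))}\,dy\le\Phi_k.$$
By (5.3), $\|\nabla^2u\|_2\le C\|f\|_2$. The pressure bound follows from $\nabla\phi=f+\Delta u$.

### Part (b) for $p<2$

Let $T$ be the transpose of the $L^2$-bounded operator $f\mapsto\nabla^2u$. For $g\in C_c^\infty(\Omega)$, the field $Tg$ solves (1.1) with force $f_i=\partial_j\partial_kg_{ijk}$. So the second bound in (5.1) holds for $Tg$ when $g$ vanishes on $B(x,8r)$. By approximation, it holds for every $g\in L^2$ that vanishes on $B(x,16r)$. By (P3), $T$ is bounded on $L^{p'}$. Duality and density give (b). ∎

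## 6. Proof of Theorem C

Let $\Omega$ be a Lipschitz domain of diameter 1. Constants may now depend on $\Omega,p,m,\theta$. Write $\Omega(x,r)=\Omega\cap B(x,r)$ and $Q=I-\mathbb P$. We use the bound $|B(x,r)\cap\{\delta<s\}|\le Csr^{d-1}$ and three standard facts.

**(L1)** There is $L\ge1$ such that, for all $x$ and $r$,
$$\inf_c\|\phi-c\|_{\Omega(x,r)}\le C\|\nabla\phi\|_{W^{-1,2}(\Omega(x,Lr))}\le C\|\min(\delta,r)\nabla\phi\|_{\Omega(x,Lr)}.$$
This is (P1) on a ball, a boundary cylinder or $\Omega$, followed by the Hardy and Poincaré inequalities.

**(L2)** (De Giorgi–Nash, after flattening and reflection.) There is $\alpha_0>0$ with the following property. If $x\in\Omega$, $s\le r\le1$, and $\psi$ is harmonic in $\Omega(x,2r)$ with zero Neumann data on $\partial\Omega\cap B(x,2r)$, then
$$\operatorname{osc}_{\Omega(x,s)}\psi\le C(s/r)^{\alpha_0}r^{-d/2}\inf_c\|\psi-c\|_{\Omega(x,2r)}.$$

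**(L3)** For $0\le\gamma<1/2$, $Q$ is bounded on $H^\gamma(\Omega)$ [FMM, MM], and $\|\delta^{-\gamma}g\|_2\le C\|g\|_{H^\gamma(\Omega)}$ [Gr, §1.4.4].

Fix $\gamma\in(0,1/2)$ with $1/2-\gamma<\alpha_0$. For $2\le p\le\infty$, put
$$[g]_R(x)=|B_R|^{-1/2}\|g\|_{B(x,R)},\qquad \|g\|_{p,R}=\big\|[g]_R\big\|_{L^p(\mathbb R^d)}.$$
Changing $R$ by a fixed factor gives an equivalent norm. Young's inequality gives $\|[g]_r\|_{p,R}\le\|g\|_{p,R}$. Up to a power of $R$, the norm is equivalent to the $\ell^p$ norm of the $L^2$ norms over a grid of cubes of side $R$. So Riesz–Thorin interpolation in $p$ applies.

### The pressure is of lower order away from a boundary layer

**Lemma 6.1.** *Let $0<t\le R$ and $2\le p\le\infty$. If $g\in L^2(\Omega)$ is supported in $\{\delta\le t\}$, then*
$$\|\delta^\gamma Qg\|_{p,R}\le Ct^\gamma\|g\|_{p,R}.$$

*Proof.* By interpolation, it suffices to treat $p=2$ and $p=\infty$.

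*The case $p=2$.* Fix $\gamma<\gamma'<1/2$. Let $\xi$ be supported in $\Omega\cap\{\delta>s\}$, where $s\ge4t$, and let $\xi_s$ be its radial mollification at scale $s/2$. Since $Qg$ is harmonic where $\delta>t$, (L3) gives
$$\Big|\int Qg\cdot\xi\Big|=\Big|\int g\cdot Q\xi_s\Big|\le Ct^{\gamma'}\|g\|_2\|\xi_s\|_{H^{\gamma'}}\le C(t/s)^{\gamma'}\|g\|_2\|\xi\|_2.$$
Sum over dyadic $s$, and use $\|Qg\|_2\le\|g\|_2$ where $\delta\le4t$.

*The case $p=\infty$.* Let $\|g\|_{\infty,R}=1$. It suffices to bound $[\delta^\gamma Qg]_R(x)$ for $x\in\Omega$. Put $s=\delta(x)+R$ and $s_k=2^ks$. Let $g_0$ be the restriction of $g$ to $B(x,4s)$. For $k\ge1$, let $g_k$ be its restriction to $\{2s_k\le|y-x|<4s_k\}$. Covering the boundary layer by balls of radius $R$ gives $\|g_k\|_2^2\le CRs_k^{d-1}$.

Write $Qg_k=\nabla\psi_k$. By (L1) and the case $p=2$,
$$s_k^{-d/2}\inf_c\|\psi_k-c\|_{\Omega(x,2s_k)}\le Ct^\gamma R^{1/2}s_k^{1/2-\gamma}.$$
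For $k\ge1$, (L2) gains a factor $2^{-k\alpha_0}$ on passing to $\Omega(x,2s)$. By the choice of $\gamma$, and since $R\le s$,
$$\sum_{k\ge0}s^{-d/2}\inf_c\|\psi_k-c\|_{\Omega(x,2s)}\le Ct^\gamma s^{1-\gamma}. \tag{6.1}$$

If $\delta(x)\ge4R$, every $\psi_k$ is harmonic in $B(x,\delta(x)/2)$. Then (6.1) gives $|Qg|\le C(t/s)^\gamma$ on $B(x,R)$, where $\delta\le s$. If $\delta(x)<4R$, then $s\simeq R$. In that case, estimate $\nabla\psi_0$ by the case $p=2$, and the other terms by Caccioppoli's inequality and (6.1). In both cases $[\delta^\gamma Qg]_R(x)\le Ct^\gamma$. ∎

The next lemma replaces the pressure estimate of [SW].

**Lemma 6.2.** *There is $t_0>0$ with the following property. Let $(u,\phi)$ solve (1.1) with force $h\in L^2_\sigma$. For $0<t\le t_0$, put $\mathcal E=1_{\{\delta<5t\}}(|h|+t^{-1}|\nabla u|)$. Then, for all $R\ge t$ and $2\le p\le\infty$,*
$$\big\|\min\{\delta/t,(\delta/t)^\gamma\}\,\nabla\phi\big\|_{p,R}\le C\|\mathcal E\|_{p,R}.$$

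*Proof.* The pressure is harmonic. Averaging $\nabla\phi=h+\Delta u$ against a radial mollifier gives
$$\frac{\delta(x)}t|\nabla\phi(x)|\le C\delta(x)^{-d}\int_{B(x,\delta(x)/2)}\mathcal E\qquad\text{if }\delta(x)\le3t. \tag{6.2}$$
The $L^2$ maximal theorem, applied on balls of radius comparable to $R$, gives the required bound on $\{\delta\le3t\}$.

Patching the vertical directions of the boundary charts gives a smooth field $\nu$, with $|\nu|\le1$, such that
$$x+s\nu(x)\in\Omega,\qquad \delta(x+s\nu(x))\ge c(\delta(x)+s)$$
whenever $x\in\Omega$, $\delta(x)\le t_0$ and $0\le s\le t_0$. Define
$$\tilde\phi(x)=\phi\big(x+(t-\delta(x))_+\nu(x)\big).$$
Then $\tilde\phi\in H^1(\Omega)$, and $\tilde\phi=\phi$ where $\delta\ge t$. By (6.2), $|\nabla\tilde\phi|\le C[\mathcal E]_{3t}$ where $\delta\le3t$.

Choose $\chi\in C_c^\infty(\Omega)$ with $\chi=0$ for $\delta\le t$, $\chi=1$ for $\delta\ge3t$, and $|\nabla^j\chi|\le Ct^{-j}$ for $j\le2$. Put $W=\nabla u-(\nabla u)^T$, so that $\operatorname{div}W=\Delta u$. Then
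$$\nabla\tilde\phi=h+\operatorname{div}(\chi W)+g,\qquad g=(1-\chi)(\nabla\tilde\phi-h)-W\nabla\chi.$$
This identity shows that $\operatorname{div}(\chi W)\in L^2$. That field has compact support, and it is solenoidal because $W$ is skew. So $Q$ annihilates both it and $h$, and
$$\nabla\tilde\phi=Qg.$$
The field $g$ is supported in $\{\delta\le3t\}$ and satisfies $\|g\|_{p,R}\le C\|\mathcal E\|_{p,R}$. Lemma 6.1, with $3t$ and $3R$, gives the bound on $\{\delta>3t\}$. ∎

### Local regularity

From now on, $p$ and $m$ are as in Theorem C. Let $f\in L^p_\sigma$ and $u=(\lambda+A)^{-1}f$, where $\lambda=0$ or $|\arg\lambda|\le\pi-\theta$.

**Lemma 6.3.** *There are $p_0\in[2,p)$, $q\ge p$ and $L'\ge1$, with $q>p$ if $p<\infty$, such that for $r\le1$, $|\lambda|r^2\le1$ and $B=B(x,r)$,*
$$r^{-d/q}\|u\|_{L^q(B)}\le Cr^{-d/2}\big\||u|+r|\nabla u|\big\|_{L'B}+Cr^{2-d/p_0}\|f\|_{L^{p_0}(L'B)}.$$

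*Proof.* Choose $2=k_0<\dots<k_J=\min(m,p)$ with $1/k_{j-1}-1/k_j<1/d$, and put $p_0=k_{J-1}$. Let $B^j=2^{J-j}B$ and
$$Y_j=r^{-d/k_j}\big\||u|+r|\nabla u|+r|\phi|\big\|_{L^{k_j}(\Omega\cap B^j)}.$$
After subtracting a constant from $\phi$, (L1) bounds $Y_0$ by the right side of the lemma.

Let $\eta$ be a standard cutoff supported in $B^{j-1}$ and equal to 1 on $B^j$. Then
$$-\Delta(\eta u)+\nabla(\eta\phi)=g-\operatorname{div}(u\otimes\nabla\eta),\qquad \operatorname{div}(\eta u)=u\cdot\nabla\eta,$$
where $g=\eta(f-\lambda u)-(\nabla u)\nabla\eta+\phi\nabla\eta$.

Put $k=k_j$ and $1/k_*=1/k+1/d$, so that $1<k_*<k_{j-1}$. Property $(W_k)$ holds by interpolation. Together with (P1) and the embedding $L^{k_*}\subset W^{-1,k}$, it gives
$$\|\nabla(\eta u)\|_k+\|\eta\phi\|_k\le C\big(\|g\|_{k_*}+r^{-1}\|u\|_{L^k(B^{j-1})}+\|\eta\phi\|_1\big).$$
The Hölder and Sobolev inequalities now yield $Y_j\le CY_{j-1}+Cr^{2-d/p_0}\|f\|_{L^{p_0}(B^0)}$. Since $1/p>1/k_J-1/d$, one more Sobolev embedding finishes the proof. ∎

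With the energy estimate and a fixed $r$, Lemma 6.3 gives, for any fixed $\lambda_0$,
$$\|u\|_p\le C\|f\|_p\qquad\text{for }|\lambda|\le\lambda_0. \tag{6.3}$$

### Comparison with the Euclidean resolvent

For $\lambda\ne0$, put $t=|\lambda|^{-1/2}$. Let $u_0=(\lambda-\Delta)^{-1}f=k_\lambda*f$ on $\mathbb R^d$. For some $c_0=c_0(\theta)>0$, the Bessel kernel $k_\lambda$ satisfies
$$|\lambda||k_\lambda(x)|+t^{-1}|\nabla k_\lambda(x)|\le C\mathcal K(x)e^{-c_0|x|/t},\qquad \mathcal K(x)=t^{-1}|x|^{1-d}e^{-c_0|x|/t}. \tag{6.4}$$

**Proposition 6.4.** *There is $\varepsilon\ge0$, positive if $p<\infty$, such that for $t\le t_0$,*
$$|\lambda|\,\|\omega_t^{-1}(u-u_0)\|_{L^p(\Omega)}\le C\|\omega_tf\|_p,\qquad \omega_t=\min(\delta/t,\,t/\delta)^\varepsilon.$$

*Proof.* **Step 1: absorbing the pressure.** Let $R=Nt$ with $N\ge\max(1,1/c_0)$. Put
$$w=e^{-\delta/R},\qquad U=|\lambda||u|+t^{-1}|\nabla u|.$$
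Let $\eta$ be a cutoff between $B(x,R)$ and $B(x,2R)$, and test the equation with $\eta^2\bar u$. Since $\lambda$ lies in a sector, for every constant $c$,
$$|\lambda|\|\eta u\|_2^2+\|\eta\nabla u\|_2^2\le C\|\eta u\|_2\,\big\||f|+R^{-1}|\nabla u|+R^{-1}|\phi-c|\big\|_{\Omega(x,2R)}.$$
By (L1),
$$[U]_R\le C\big[\,|f|+N^{-1}U+\min(\delta/R,1)|\nabla\phi|\,\big]_{2LR}.$$

The weight $w$ is comparable to a constant on each ball of radius $2LR$, and $w\simeq1$ where $\delta<5t$. Also
$$\min(\delta/R,1)\le N^{-\gamma}\min\{\delta/t,(\delta/t)^\gamma\}.$$
Multiply the bound for $[U]_R$ by $w$, take $L^p$ norms, and apply Lemma 6.2 with $h=f-\lambda u$. This gives
$$\|wU\|_{p,R}\le C\|wf\|_{p,R}+CN^{-\gamma}\|wU\|_{p,R},$$
with $C$ independent of $N$. All these norms are finite. Fix $N$ large enough to absorb the last term. Using Lemma 6.2 again, we obtain
$$\|wU\|_{p,t}+\big\|\min\{\delta/t,(\delta/t)^\gamma\}\nabla\phi\big\|_{p,t}\le C\|wf\|_{p,t}. \tag{6.5}$$

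**Step 2: inside the layer.** Put $\delta_t=\min(1,\delta/t)$. For $0\le a<1$, the averages of $\delta_t^{-a}$ over balls of radius at least $t$ are bounded. If $p=\infty$, set $\varepsilon=0$. Otherwise choose
$$0<\varepsilon<\min\Big\{\gamma,\ \frac1{p_0}-\frac1p,\ \frac1p-\frac1q,\ \frac1{dp}\Big\}.$$
Put $\mathcal F=\|\delta_t^\varepsilon wf\|_p$, so that $\mathcal F\le C\|\omega_tf\|_p$.

On balls of radius comparable to $t$, Hölder's inequality bounds the $L^{p_0}$ average of $f$ by the $L^p$ average of $\delta_t^\varepsilon f$. In particular, the right side of (6.5) is at most $C\mathcal F$. It also bounds the $L^p$ average of $\delta_t^{-\varepsilon}u$ by the $L^q$ average of $u$. Apply Lemma 6.3 with $r=t$ on a covering of the layer with bounded overlap, and use (6.5):
$$\|\delta_t^{-\varepsilon}\lambda u\|_{L^p(\{\delta\le3t\})}\le C\mathcal F. \tag{6.6}$$

The same bound holds for $u_0$. Indeed, on the layer, (6.4) gives $|\lambda u_0|\le C\mathcal K*(w|f|)$, which suffices if $p=\infty$. For $p<\infty$, Hölder's inequality on cubes of side $t$ gives $\mathcal K*\delta_t^{-a}\le C$ for $0\le a<1/d$. Taking $a=\varepsilon p'$ yields
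$$\big(\mathcal K*(w|f|)\big)^p\le C\,\mathcal K*\big(\delta_t^\varepsilon w|f|\big)^p.$$
Multiply by $\delta_t^{-\varepsilon p}$, integrate, and take $a=\varepsilon p$.

**Step 3: outside the layer.** Let $v=u-u_0$, and let $\chi$ be the cutoff from Lemma 6.2. On $\mathbb R^d$,
$$(\lambda-\Delta)(\chi v)=-\chi\nabla\phi+v\Delta\chi-2\operatorname{div}(v\otimes\nabla\chi).$$
The mean value property and (6.5) give $\|(1+\delta/t)^\gamma\chi\nabla\phi\|_p\le C\mathcal F$. Step 2 controls $\lambda v$ on the support of $\nabla\chi$. Since
$$1+\delta(x)/t\le(1+\delta(y)/t)(1+|x-y|/t),$$
Young's inequality and (6.4) yield
$$|\lambda|\,\|(1+\delta/t)^\gamma\chi v\|_p\le C\mathcal F.$$
Together with Step 2, this proves the proposition. ∎

*Proof of Theorem C.* Put $\lambda_0=t_0^{-2}$. Since $\omega_t\le1$ and $|\lambda|\|u_0\|_p\le C\|f\|_p$, Proposition 6.4 and (6.3) give (1.2).

Let $p<\infty$. Then $A_p$ is invertible and sectorial of angle 0, and it is densely defined because $L^p_\sigma$ is reflexive. Let $h$ be bounded and holomorphic on $\{|\arg z|<2\theta\}$, with power decay at $0$ and $\infty$. Write $v_\lambda=u-u_0$, and let $\Gamma=\{|\arg\lambda|=\pi-\theta\}$ be suitably oriented. Then
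$$h(A_p)f=\big(h(-\Delta)f\big)\big|_\Omega+\frac1{2\pi i}\int_\Gamma h(-\lambda)v_\lambda\,d\lambda.$$
By Mikhlin's theorem, the first term has norm at most $C\|h\|_\infty\|f\|_p$.

For $|\lambda|\le\lambda_0$, (6.3), (6.4) and the boundedness of $\Omega$ give $\|v_\lambda\|_{L^p(\Omega)}\le C|\lambda|^{-1/2}\|f\|_p$, which is integrable. For the rest of the contour, let $g\in L^{p'}(\Omega)$. Proposition 6.4 gives
$$\int_{\Gamma\cap\{|\lambda|\ge\lambda_0\}}\Big|\int_\Omega v_\lambda\cdot g\Big|\,|d\lambda|\le C\int_0^\infty\|\omega_tf\|_p\|\omega_tg\|_{p'}\,\frac{dt}t\le C\|f\|_p\|g\|_{p'}.$$
The last step uses Hölder's inequality, Fubini's theorem, and $\int_0^\infty\omega_t(x)^a\,dt/t=2/(a\varepsilon)$. Thus $\|h(A_p)\|\le C_\theta\|h\|_\infty$ for every small $\theta>0$. ∎

## 7. Proof of Theorem B

By Theorem A(a), a bounded convex domain satisfies $(W_m)$ for every $m\in(2,\infty)$. Theorem C gives (1.2) for $2<p\le\infty$ and the calculus for $2<p<\infty$. The case $p=2$ is the spectral theorem.

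On convex domains, $\mathbb P$ is bounded on $L^p$ for all $1<p<\infty$ [GS1]. Hence $(L^p_\sigma)^*=L^{p'}_\sigma$. For $p<2$, the inverse of the adjoint of $A_{p'}$ is the continuous extension of $A^{-1}$. So this adjoint is $A_p$, and it inherits both properties.

A bounded $H^\infty$-calculus of angle 0 on a closed subspace of $L^p$ implies maximal regularity and $D(A_p^{1/2})=[L^p_\sigma,D(A_p)]_{1/2}$; see [PS, Ch. 3–4].

If $u\in W^{2,p}\cap W^{1,p}_{0,\sigma}$, then uniqueness in Theorem A(a) gives $u=A_p^{-1}(-\mathbb P\Delta u)$. So this space embeds in $D(A_p)$ for all $1<p<\infty$. For $p\le2$, Theorem A(b) gives the reverse inclusion.

It remains to identify the square root domain. On a convex domain, the Bogovskiĭ operator $\mathcal B_\Omega$ is a pseudodifferential operator of order $-1$. It preserves support in $\overline\Omega$ and inverts the divergence on mean-zero distributions supported there [CM]. Hence $I-\mathcal B_\Omega\operatorname{div}$, acting on zero extensions, maps $L^p$ boundedly to $L^p_\sigma$ and $W^{2,p}_0$ boundedly to $D(A_p)$. It fixes $W^{1,p}_{0,\sigma}$. Since $[L^p,W^{2,p}_0]_{1/2}=W^{1,p}_0$ [JK, §2], we obtain
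$$\|A_p^{1/2}v\|_p\le C\|\nabla v\|_p,\qquad v\in W^{1,p}_{0,\sigma},\quad 1<p<\infty.$$

Conversely, let $u\in D(A_p)\subset W^{1,p}_{0,\sigma}$, and let $g\in L^{p'}$ be a matrix field. Let $v\in W^{1,p'}_{0,\sigma}$ solve (1.1) with $f=-\operatorname{div}g$. Then
$$\Big|\int\nabla u:g\Big|=\Big|\int\nabla u:\nabla v\Big|=\Big|\int A_p^{1/2}u\cdot A_{p'}^{1/2}v\Big|\le C\|A_p^{1/2}u\|_p\|g\|_{p'}.$$
So $\|\nabla u\|_p\le C\|A_p^{1/2}u\|_p$. Since $D(A_p)$ is a core for $A_p^{1/2}$, it follows that $D(A_p^{1/2})=W^{1,p}_{0,\sigma}$. ∎

## References

[AGH] K. Abe, Y. Giga, M. Hieber, Stokes resolvent estimates in spaces of bounded functions, *Ann. Sci. Éc. Norm. Supér.* 48 (2015).

[BG] D. Breit, A. Gaudin, Optimal regularity results for the Stokes–Dirichlet problem, arXiv:2511.19091.

[BS] R. Brown, Z. Shen, Estimates for the Stokes operator in Lipschitz domains, *Indiana Univ. Math. J.* 44 (1995).

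[CM] M. Costabel, A. McIntosh, On Bogovskiĭ and regularized Poincaré integral operators for de Rham complexes on Lipschitz domains, *Math. Z.* 265 (2010).

[CN] J. Cheeger, A. Naber, Lower bounds on Ricci curvature and quantitative behavior of singular sets, *Invent. Math.* 191 (2013).

[Da] M. Dauge, Stationary Stokes and Navier–Stokes systems on two- or three-dimensional domains with corners I, *SIAM J. Math. Anal.* 20 (1989).

[FMM] E. Fabes, O. Mendez, M. Mitrea, Boundary layers on Sobolev–Besov spaces and Poisson's equation for the Laplacian in Lipschitz domains, *J. Funct. Anal.* 159 (1998).

[Ga] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.

[Gr] P. Grisvard, *Elliptic Problems in Nonsmooth Domains*, Pitman, 1985.

[GS1] J. Geng, Z. Shen, The Neumann problem and Helmholtz decomposition in convex domains, *J. Funct. Anal.* 259 (2010).

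[GS2] J. Geng, Z. Shen, Resolvent estimates in $L^\infty$ for the Stokes operator in nonsmooth domains, arXiv:2408.03844.

[GT] F. Gabel, P. Tolksdorf, The Stokes operator in two-dimensional bounded Lipschitz domains, *J. Differential Equations* 340 (2022).

[JK] D. Jerison, C. Kenig, The inhomogeneous Dirichlet problem in Lipschitz domains, *J. Funct. Anal.* 130 (1995).

[KM1] V. Kozlov, V. Maz'ya, Boundary behavior of solutions to linear and nonlinear elliptic equations in plane convex domains, *Math. Res. Lett.* 8 (2001).

[KM2] V. Kozlov, V. Maz'ya, Asymptotic formula for solutions to elliptic equations near the Lipschitz boundary, *Ann. Mat. Pura Appl.* 184 (2005).

[KMS] V. Kozlov, V. Maz'ya, C. Schwab, On singularities of solutions to the Dirichlet problem of hydrodynamics near the vertex of a cone, *J. Reine Angew. Math.* 456 (1994).

[KO] R. B. Kellogg, J. E. Osborn, A regularity result for the Stokes problem in a convex polygon, *J. Funct. Anal.* 21 (1976).

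[KW] P. Kunstmann, L. Weis, New criteria for the $H^\infty$-calculus and the Stokes operator on bounded Lipschitz domains, *J. Evol. Equ.* 17 (2017).

[Li] S. Liang, Maximal regularity for the Stokes operator in bounded $C^1$ domains, arXiv:2611.04464.

[Ma] V. Maz'ya, Seventy five (thousand) unsolved problems in analysis and partial differential equations, *Integral Equations Operator Theory* 90 (2018).

[MM] M. Mitrea, S. Monniaux, The regularity of the Stokes operator and the Fujita–Kato approach to the Navier–Stokes initial value problem in Lipschitz domains, *J. Funct. Anal.* 254 (2008).

[MR] V. Maz'ya, J. Rossmann, *Elliptic Equations in Polyhedral Domains*, AMS, 2010.

[MW] M. Mitrea, M. Wright, Boundary value problems for the Stokes system in arbitrary Lipschitz domains, *Astérisque* 344 (2012).

[PS] J. Prüss, G. Simonett, *Moving Interfaces and Quasilinear Parabolic Evolution Equations*, Birkhäuser, 2016.

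[S1] Z. Shen, Bounds of Riesz transforms on $L^p$ spaces for second order elliptic operators, *Ann. Inst. Fourier* 55 (2005).

[S2] Z. Shen, Resolvent estimates in $L^p$ for the Stokes operator in Lipschitz domains, *Arch. Ration. Mech. Anal.* 205 (2012).

[S3] Z. Shen, Resolvent estimates for the Stokes operator in a three-dimensional Lipschitz domain, arXiv:2609.02552.

[SW] G. Simonett, M. Wilke, $H^\infty$-calculus for the surface Stokes operator and applications, *J. Math. Fluid Mech.* 24 (2022).

[T1] P. Tolksdorf, On the $L^p$-theory of the Navier–Stokes equations on three-dimensional bounded Lipschitz domains, *Math. Ann.* 371 (2018).

[T2] P. Tolksdorf, The Stokes resolvent problem: optimal pressure estimates and remarks on resolvent estimates in convex domains, *Calc. Var. Partial Differential Equations* 59 (2020), 154.
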